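\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bm}{\mathbf m}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Small fractional parts of polynomials in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field and let $f_1,\dots,f_h$ be polynomials over $K\otimes\mathbb R$ of degree at most $k$, without constant term. For $k\ge6$ we find a nonzero integer $n$ of $K$, with all conjugates at most $N$ in modulus, such that every $f_i(n)$ lies within $O(N^{-1/(hk(k-1))+\e})$ of an integer of $K$. The exponent is independent of $K$, and its order in $h$ is best possible. For one quadratic polynomial we obtain the exponent $1/2$ of Heilbronn and Schmidt in every number field.
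\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $r$ with ring of integers $\OO$, and put $K_\infty=K\otimes\mathbb R$. The letter $\sigma$ runs over the $r$ embeddings of $K$ in $\mathbb C$, extended to $K_\infty$. Write
\[
|x|=\max_\sigma|\sigma x|,\qquad \|x\|=\min_{a\in\OO}|x-a|,
\]
and for vectors take the maximum over the coordinates. Let $\mathcal J_{s,k}(N)$ count the solutions of
\[
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j\qquad(1\le j\le k)
\]
in $\OO$ with $|x_i|,|y_i|\le N$. For every $\e>0$,
\begin{equation}\label{vmv}
\mathcal J_{s,k}(N)\ll_{K,k,\e}N^{rs+\e}\qquad(s=k(k+1)/2).
\end{equation}
This was proved by Wooley \cite[\S15]{woo}, the case $K=\mathbb Q$ having been completed by Bourgain, Demeter and Guth \cite{bdg}. We use \eqref{vmv} to carry the problems of Heilbronn and Schmidt over to $K$, with exponents that do not deteriorate as $r$ grows. The inequalities in question are
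\begin{gather}
\min_{n\in\OO,\ 0<|n|\le N}\ \max_{1\le i\le h}\|f_i(n)\|\ll_{K,h,k,\e}N^{-\theta_{h,k}+\e},\tag{i}\\
\min_{n\in\OO,\ 0<|n|\le N}\|f(n)\|\ll_{K,k,\e}N^{-\theta_k+\e}.\tag{ii}
\end{gather}
Here $f,f_1,\dots,f_h$ are arbitrary polynomials in $K_\infty[x]$ of degree at most $k$ that vanish at $0$.

\begin{thm}\label{t1}
Let $h\ge1$. In every number field, \textup{(i)} holds with
\[
\theta_{h,k}=\frac1{hk(k-1)}\quad(k\ge6),\qquad \theta_{h,k}=\frac1{5hk}\quad(2\le k\le5).
\]
\end{thm}

\begin{thm}\label{t2}
Let $k\ge2$. In every number field, \textup{(ii)} holds with $\theta_k=1/(k(k-1))$.
\end{thm}

For example, given complex $\alpha,\beta$, there is a Gaussian integer $n$ with $0<|n|\le N$ for which $\alpha n^2+\beta n$ is within $O(N^{-1/2+\e})$ of a Gaussian integer.

The earlier results known to us all concern $K=\mathbb Q$.
\medskip

(i) Schmidt \cite{sch} obtained the exponent $1/(h^2+h)$ for the polynomials $\alpha_in^2$; see \cite{b86} for the work that followed. Maynard \cite{may} reached $c_k/h$ with $c_k>0$, and Lau \cite{lau} gave the value $1/(10.5\,hk(k-1))$. For general $K$ one can restrict $n$ to $\mathbb Z$ and take coordinates in an integral basis. Lau's theorem then gives $1/(10.5\,rhk(k-1))$. Theorem \ref{t1} removes the factor $r$, and for $k\ge6$ also the factor $10.5$.
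\medskip

(ii) The exponent $1/2$ is due to Heilbronn \cite{hei} for $\alpha n^2$ and to Schmidt \cite{sch} for $\alpha n^2+\beta n$. Baker obtained $2^{1-k}$ in \cite{b82}, and $1/(2k(k-1))$ for $k\ge8$ in \cite{b16}. When $K=\mathbb Q$ and $3\le k\le5$, the first of these is better than Theorem \ref{t2}.
\medskip

No exponent above $1/h$ is possible in (i). Indeed, the set of $\boldsymbol\alpha\in(K_\infty/\OO)^h$ with $\|n\boldsymbol\alpha\|\le\delta$ for some $0<|n|\le N$ has measure $O(N^r\delta^{rh})$. Thus Theorem \ref{t1} determines the order of the exponent as a function of $r$ and $h$. We do not determine its true dependence on $k$.

The analytic tool is Theorem \ref{t3}. Its rational prototype, in a range half as wide, is Baker's \cite[Theorem 4]{b16}. We use his two-stage procedure, in which a rough approximation coming from the mean value is sharpened by means of complete sums. Reducing the dimension by collecting dual vectors is Schmidt's idea \cite{sch}. That many of these vectors share a denominator, and that this can be shown by adding fractions, was discovered by Maynard \cite{may}; Lemma \ref{common} adapts his argument.

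\section{Weyl sums in a number field}

Let $\OO^*$ be the inverse different and put $E(x)=\exp(2\pi i\Tr x)$. We have $d\OO^*\subset\OO$ for some positive integer $d$. On replacing $f_i$ by $f_i/d$, we may therefore let \emph{$\|x\|$ denote the distance from $x$ to $\OO^*$} from now on. Note that $\|ux\|\le|u|\,\|x\|$ for $u\in\OO$. Implied constants may depend on $K,h,k,\e,\eta$.

We use Minkowski's theorem in the following form. If $\fq\subset\OO$ is a nonzero ideal and $Z_\sigma=Z_{\bar\sigma}\ge1$, then there is a nonzero $u\in\fq$ with
\begin{equation}\label{mink}
|\sigma u|\le L/Z_\sigma\quad\text{for all }\sigma,\qquad L=c_K\Big(\Nm\fq\prod_\sigma Z_\sigma\Big)^{1/r}.
\end{equation}
The \emph{denominator} of $\boldsymbol\gamma\in K^k$ is the ideal of all $z\in\OO$ with $z\boldsymbol\gamma\in(\OO^*)^k$.

At each archimedean place fix a nonzero smooth function $w_v\ge0$ supported in $1/2\le|x_v|\le1$, and let $w=\prod_vw_v$. For $g(x)=\alpha_kx^k+\dots+\alpha_1x$ put
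\[
S(g;P)=P^{-r}\sum_{n\in\OO}w(n/P)E(g(n)).
\]

\begin{thm}\label{t3}
Let $k\ge2$ and $\e,\eta>0$, and let $P$ be sufficiently large. Suppose that
\[
|S(g;P)|\ge H^{-r},\qquad 1\le H\le P^{1/(k(k-1))-\e}.
\]
Then we can write $\alpha_j=\gamma_j+\beta_j$ $(1\le j\le k)$ with $\boldsymbol\gamma\in K^k$ in such a way that
\begin{equation}\label{inv}
\Nm\fq\prod_\sigma Z_\sigma\le(H^kP^\eta)^r,
\end{equation}
where $\fq$ is the denominator of $\boldsymbol\gamma$ and $Z_\sigma=\max(1,P|\sigma\beta_1|,\dots,P^k|\sigma\beta_k|)$.
\end{thm}

When $r$ is large, \eqref{inv} may give no useful bound for an individual $Z_\sigma$. This will not matter, since \eqref{mink} involves only the product.

Normalize Haar measure on $K_\infty$ so that $\OO$ has covolume $1$, and put
\[
V(\boldsymbol\gamma)=\frac1{\Nm\fq}\sum_{n\bmod\fq}E\Big(\sum_j\gamma_jn^j\Big),\qquad
I(\boldsymbol\beta)=\int w(x)E\Big(\sum_j\beta_jP^jx^j\Big)dx.
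\]

\begin{lem}\label{poisson}
Let $\eta>0$ and let $P$ be large. Suppose that $0\ne q\in\OO$ and $a_2,\dots,a_k\in\OO^*$ satisfy
\[
|q|\le L\le P^{1-2\eta},\qquad|q\alpha_j-a_j|\le LP^{-j}\quad(2\le j\le k),
\]
and that $|S(g;P)|\ge P^{-r}$. Then there is $a_1\in\OO^*$ with $|q\alpha_1-a_1|\le LP^{\eta-1}$. With $\gamma_j=a_j/q$ and $\beta_j=\alpha_j-\gamma_j$ we have $|S(g;P)|\le2|V(\boldsymbol\gamma)I(\boldsymbol\beta)|$.
\end{lem}

\begin{proof}
Poisson summation in each residue class modulo $q$ gives
\[
S(g;P)=\sum_{b\in\OO^*}V(b/q,\gamma_2,\dots,\gamma_k)\,I(\alpha_1-b/q,\beta_2,\dots,\beta_k).
\]
Let $y=q\alpha_1-b$, suppose that $|y|>LP^{\eta-1}$, and choose $\sigma$ with $|\sigma y|=|y|$. At the corresponding place, the linear coefficient of the phase in $I$ has modulus $\lambda=P|y|/|\sigma q|$. The other coefficients have modulus at most $L/|\sigma q|\le\lambda P^{-\eta}$. Repeated integration by parts gives
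\[
I\ll_A\lambda^{-A}\le(P|y|/L)^{-A}
\]
for every $A$. These $b$ contribute $O(P^{-2r})$ in total. At most one $b$ remains, since $LP^{\eta-1}\le P^{-\eta}$, and the lemma follows.
\end{proof}

\begin{lem}\label{local}
With $\fq$ and $Z_\sigma$ defined as in Theorem \ref{t3}, we have, for every $\delta>0$,
\[
V(\boldsymbol\gamma)I(\boldsymbol\beta)\ll_\delta\Big(\Nm\fq\prod_\sigma Z_\sigma\Big)^{-1/k+\delta}.
\]
\end{lem}

\begin{proof}
The estimate $V(\boldsymbol\gamma)\ll(\Nm\fq)^{-1/k+\delta}$ is Hua's theorem \cite{hua}. The integral factors over the places. A real place contributes $O(Z_\sigma^{-1/k})$, by \cite[Theorem 7.3]{vau} and partial integration. At a complex place it suffices to prove that
\[
\int_{\mathbb C}w_v(x)\exp\big(2\pi i(p(x)+\overline{p(x)})\big)\,dx\ll Z^{-2/k}\log2Z,
\]
where $p(0)=0$, $\deg p\le k$, and the largest coefficient of $p$ has modulus $Z\ge1$.

Let $\rho(x)$ be the minimum of $1$ and the distances from $x$ to the zeros of $p'$. Factorizing $p'$ shows that $p^{(j)}\ll|p'|\rho^{1-j}$. For $|x|\le1$ we have $\max_{j\ge1}|p^{(j)}(x)|\gg Z$, and so $|p'|\gg Z\rho^{k-1}$.

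Remove the discs of radius $\rho_0=Z^{-1/k}$ about the zeros of $p'$, at a cost $O(\rho_0^2)$. On the remaining region integrate by parts once with respect to $\partial/\partial x$. The boundary term is $\ll\rho_0/(Z\rho_0^{k-1})=\rho_0^2$. The new integrand is $\ll|\partial(w_v/p')|\ll Z^{-1}\rho^{-k}$, whose integral is $\ll\rho_0^2\log2Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We may assume that $\eta<\e/5$. Put $s=k(k-1)/2$. For $\boldsymbol\theta\in(K_\infty/\OO^*)^{k-1}$ define
\begin{align*}
T(\boldsymbol\theta)&=\sum_{|n|\le2P}E(\alpha_kn^k+\theta_{k-1}n^{k-1}+\dots+\theta_1n),\\
T^*(\boldsymbol\theta)&=\int_{K_\infty}|T(\theta_1+\xi/P,\theta_2,\dots,\theta_{k-1})|\,(1+|\xi|)^{-r-1}d\xi.
\end{align*}
By H\"older's inequality, orthogonality and \eqref{vmv},
\begin{equation}\label{moment}
\int T^*(\boldsymbol\theta)^{2s}d\boldsymbol\theta\ll\mathcal J_{s,k-1}(2P)\ll P^{rs+\eta}.
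\end{equation}

We now use Vinogradov's shifts. For $y\in\OO$ with $|y|\le P$, let $A_j(y)=g^{(j)}(y)/j!$, and let $B(y)$ be the box
\[
\theta_j=A_j(y)+\phi_j,\qquad|\phi_j|\le P^{-j}\quad(1\le j<k).
\]
Take $\boldsymbol\theta\in B(y)$ and replace $n$ by $n+y$ in $P^rS(g;P)$. Up to a factor of modulus $1$, the result is the sum $T(\boldsymbol\theta)$ with the weight $w_1(n/P)$ inserted, where
\[
w_1(x)=w(x+y/P)E\Big(-\sum_{j<k}\phi_jP^jx^j\Big).
\]
This function is supported in $|x|\le2$ and its derivatives of each order are $O(1)$. Fourier inversion gives $T^*\gg(P/H)^r$ throughout $B(y)$.

Each box has measure $\asymp P^{-rs}$. By \eqref{moment}, a maximal disjoint family of these boxes has
\[
\ll H^{2rs}P^\eta\le P^{r-rk\e+\eta}
\]
members. One member therefore meets $B(y)$ for $\gg P^{rk\e-\eta}$ values of $y$. For these $y$, divide the ranges of $y,A_1(y),\dots,A_{k-1}(y)$ into $O(P^{rk\e/2})$ cells in all. We find $y\ne y'$ such that, with $t=y-y'$,
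\[
|t|\le P^{1-\e/2},\qquad\|A_j(y)-A_j(y')\|\le P^{-j-\e/2}\quad(1\le j<k).
\]
Now
\[
A_j(y)-A_j(y')=(j+1)t\alpha_{j+1}+\sum_{i=j+2}^kc_{ij}\,t\alpha_i,
\]
where $c_{ij}\in\OO$ and $|c_{ij}|\ll P^{i-j-1}$. Multiplying by $k!/(j+1)!$ and using downward induction on $j$, we obtain
\[
\|(k!/j!)\,t\alpha_{j+1}\|\ll P^{-j-\e/2}\qquad(1\le j<k).
\]
Hence Lemma \ref{poisson} applies with $q=k!\,t$ and some $L\ll P^{1-\e/2}$. It gives $|V(\boldsymbol\gamma)I(\boldsymbol\beta)|\ge\frac12H^{-r}$, and Lemma \ref{local} with $\delta$ sufficiently small yields \eqref{inv}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

Take $\e$ small in terms of $K,h,k$, put $\eta=\e^3$, and let $N$ be large. The letter $C$ denotes a constant depending only on $K,h,k$, not always the same. Let
\[
M=N^{1/(hJ)-\e},
\]
where $J=k\max(k-1,5)$ for Theorem \ref{t1}, while $h=1$ and $J=k(k-1)$ for Theorem \ref{t2}. Write $\mathbf f=(f_1,\dots,f_h)$. In both cases we assume that
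\begin{equation}\label{none}
\|\mathbf f(n)\|>N^\eta/M\qquad(n\in\OO,\ 0<|n|\le N)
\end{equation}
and derive a contradiction.

For $g=\alpha_kx^k+\dots+\alpha_1x$ put $\langle g\rangle_P=\max_jP^j\|\alpha_j\|$. This is subadditive in $g$. If $u\in\OO$ and $0<|u|\le L$, then
\begin{equation}\label{scale}
\langle g(ux)\rangle_{P/L}\le L^{-1}\langle ug\rangle_P\le\langle g\rangle_P.
\end{equation}
In the situation of Theorem \ref{t3}, the element $u$ of \eqref{mink} satisfies
\begin{equation}\label{element}
0<|u|\le L,\qquad\langle ug\rangle_P\le L,\qquad L\ll H^kP^\eta.
\end{equation}

We shall often use a covering estimate. If $\Gamma$ is a lattice and $B$ a symmetric convex body in dimension $d$, then
\begin{equation}\label{cover}
\#\big(\Gamma\cap(x+\lambda B)\big)\ll_d\lambda^d\,\#(\Gamma\cap B)\qquad(\lambda\ge1).
\end{equation}
To see this, cover $x+\lambda B$ by translates of $\frac12B$.

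For a $K$-subspace $W$ of $K^h$ put
\begin{gather*}
\Gamma_W=W\cap\OO^h,\qquad\mu(W)=\#\{\bm\in\Gamma_W:|\bm|\le M\},\\
D(W)=\big(\mu(K^h)/\mu(W)\big)^{1/r}.
\end{gather*}
If $W\subset W'$, then
\begin{equation}\label{classes}
\text{the vectors of size $O(M)$ in $\Gamma_{W'}$ occupy }O\big(\mu(W')/\mu(W)\big)\text{ classes modulo }W.
\end{equation}
This follows from \eqref{cover} on adding the $\mu(W)$ small vectors of $\Gamma_W$ to a representative of each class.

Let $0\ne q\in\OO$ and $|q|P\le N$, and write $g_\bm(x)=\bm\cdot\mathbf f(qx)$. We say that $(q,P)$ \emph{controls} $W$ if $W$ is spanned by vectors $\bm\in\OO^h$ with $|\bm|\le M$, and
\begin{equation}\label{control}
\langle g_\bm\rangle_P\ll1+|\bm|/M\qquad(\bm\in\Gamma_W).
\end{equation}
The implied constant here will be enlarged at most $h$ times. By \eqref{scale}, control is preserved on passing from $(q,P)$ to $(qu,P/L)$ with $0<|u|\le L$.

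\begin{lem}\label{large}
Let $P\ge N^{\e/2}$. Suppose that $\langle g_\bm\rangle_P\le1/(6rk)$ whenever $\bm\in\Gamma_W$ and $|\bm|\le M$. Then there are a number $H$ and a nonempty set $\RR\subset\OO^h$ with
\[
1\le H\le D(W)N^{C\eta},\qquad\#\RR\ge H^rN^{-C\eta},
\]
such that the vectors $\bm\in\RR$ lie in distinct nonzero classes modulo $W$ and satisfy $|\bm|\le M$ and $|S(g_\bm;P)|\ge H^{-r}$.
\end{lem}

\begin{proof}
Fix a smooth function $\psi$ on $K_\infty^h$, supported in $|\mathbf y|\le1$, with $\widehat\psi\ge0$ and $\widehat\psi(0)>0$. By Poisson summation, $\sum_{\bm\in\OO^h}\widehat\psi(N^\eta\bm/M)E(\bm\cdot\mathbf y)$ vanishes when $\|\mathbf y\|>N^\eta/M$. Since $w(0)=0$, \eqref{none} gives
\[
\sum_{\bm\in\OO^h}\widehat\psi(N^\eta\bm/M)\,S(g_\bm;P)=0.
\]
The terms with $|\bm|>M$ contribute $O(N^{-1})$. For the remaining $\bm\in\Gamma_W$ we have $\operatorname{Re}E(g_\bm(n))\ge1/2$ when $|n|\le P$. By \eqref{cover}, the real part of their contribution is $\gg\mu(W)N^{-rh\eta}$.

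Each class modulo $W$ contains $O(\mu(W))$ vectors with $|\bm|\le M$. In each nonzero class that contains such a vector, select one maximizing $|S(g_\bm;P)|$. These maxima are $O(1)$, their sum is $\gg N^{-rh\eta}$, and by \eqref{classes} there are $O(D(W)^r)$ of them. Discard those below $D(W)^{-r}N^{-2rh\eta}$ and divide the rest into dyadic ranges.
\end{proof}

\begin{lem}\label{extend}
Let $(q,P)$ control $W$. Let $\bm_1\in\OO^h\setminus W$ satisfy $|\bm_1|\le M$ and $\langle g_{\bm_1}\rangle_P\ll1$, and put $W'=W+K\bm_1$. Then $(qu,P/L)$ controls $W'$ for some $u\in\OO$ and $L$ with
\[
0<|u|\le L\ll D(W)/D(W').
\]
\end{lem}

\begin{proof}
Multiplying the spanning vectors by an integral basis, we see that $\Gamma_{W'}$ has covering radius $O(M)$ in its real span. Let $\mathcal B$ be the set of its vectors with $|\bm|\le C_0M$. For a suitable constant $C_0\ge1$, every $\bm\in\Gamma_{W'}$ is a sum of $O(1+|\bm|/M)$ elements of $\mathcal B$. It therefore suffices to verify \eqref{control} on $\mathcal B$.

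Let $c:W'\to K$ be the linear map with kernel $W$ and $c(\bm_1)=1$. Then $\mathfrak c=c(\Gamma_{W'})$ is a fractional ideal containing $\OO$. Put $Z_\sigma=\max_{\bm\in\mathcal B}|\sigma c(\bm)|\ge1$, and let the maximum be attained at $\bm_\sigma$.

Consider the vectors $\bm^*=\sum_\sigma x_\sigma\bm_\sigma$ with integers $0\le x_\sigma\le r$. For each $\sigma$, at most one value of $x_\sigma$ gives $|\sigma c(\bm^*)|<Z_\sigma/2$ when the other coefficients are fixed. So we can choose $\bm^*$ with $|\sigma c(\bm^*)|\ge Z_\sigma/2$ for all $\sigma$. Then
\[
\Nm(\mathfrak c^{-1})\prod_\sigma Z_\sigma\ll[\mathfrak c:c(\bm^*)\OO]=[\Gamma_{W'}:\Gamma_W+\OO\bm^*]\ll\frac{\mu(W')}{\mu(W)}.
\]
The last step follows from \eqref{classes}, because $\Gamma_W+\OO\bm^*$ also has covering radius $O(M)$.

By \eqref{mink} there is a nonzero $u\in\mathfrak c^{-1}$ with $|\sigma u|\le L/Z_\sigma$, where $L\ll D(W)/D(W')$. Let $\bm\in\mathcal B$ and $v=uc(\bm)$. Then $v\in\OO$ and $|v|\le L$, and $u\bm-v\bm_1$ is a vector of $\Gamma_W$ of size $O(LM)$. Hence $\langle ug_\bm\rangle_P\ll L$, and \eqref{scale} completes the proof.
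\end{proof}

\begin{lem}\label{common}
Let $J=k\max(k-1,5)$. Suppose that $(q,P)$ controls $W$, that $P\gg D(W)^JN^\e$, and that $H,\RR$ satisfy the conclusion of Lemma \ref{large}. Then there are a nonempty set $\RR_1\subset\RR$, an element $u\in\OO$ and a number $L$ such that
\[
0<|u|\le L\ll(\#\RR_1)^{4k/r}N^{\e/2+\eta},\qquad\langle ug_\bm\rangle_P\le L\quad(\bm\in\RR_1).
\]
\end{lem}

\begin{proof}
We have $H\le P^{1/J-\e/(2J)}$, so Theorem \ref{t3} applies to each $g_\bm$ with $\bm\in\RR$. If $H^k\le N^{\e/2}$, take a single vector and use \eqref{element}. Assume then that $H^k>N^{\e/2}$.

Write $\boldsymbol\gamma(\bm)$ for the approximation given by Theorem \ref{t3}, and $\fq_\bm$ for its denominator. Round the numbers $Z_\sigma$ up to powers of $2$. At the cost of a factor $O(\log^rN)$ in $\#\RR$, we may suppose that they do not depend on $\bm$. Thus
\[
\Nm\fq_\bm\prod_\sigma Z_\sigma\le Y:=(2H^kN^\eta)^r.
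\]
One element $u$ from \eqref{mink} now serves in \eqref{element} for all $\bm$ with a given denominator. It is therefore enough to show that some denominator occurs at least $H^{r/4}$ times.

Define $x$ by $H^{Jx}=P$, so that $1\le x\le1/\e$ and $D(W)\le H^x$. Let $l=\lceil7x/5\rceil$. Then $l\le12x/5$, and $2kl\le24Jx/25$ since $J\ge5k$.

We claim that, for $\bm_1,\dots,\bm_l\in\RR$, the class of $\sum\bm_i$ modulo $W$ determines $\sum\boldsymbol\gamma(\bm_i)$ modulo $(\OO^*)^k$. Suppose that $\sum(\bm_i-\bm_i')\in W$. By \eqref{control}, for each $j$ there is $a\in\OO^*$ such that
\[
\xi=\sum_i\big(\gamma_j(\bm_i)-\gamma_j(\bm_i')\big)-a
\]
satisfies $|\sigma\xi|\ll Z_\sigma/P$ for all $\sigma$. Also $\xi\prod_i\fq_{\bm_i}\fq_{\bm_i'}\subset\OO^*$. If $\xi\ne0$, taking norms gives
\[
P^r\ll Y^{2l}\ll P^{24r/25}N^{C\e^2},
\]
which is false because $P\gg N^\e$. This proves the claim. By \eqref{classes}, the denominator $\mathfrak s$ of $\sum\boldsymbol\gamma(\bm_i)$ takes $O(H^{rx})$ values.

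Let $\QQ$ be the set of the ideals $\fq_\bm$, and keep one vector $\bm$ for each of them. Choose an ideal $\mathfrak a$ maximizing
\[
(\Nm\mathfrak a)^\eta\,\#\{\fq\in\QQ:\mathfrak a\mid\fq\},
\]
and let $\QQ'$ be the set of integral ideals $\mathfrak b$ with $\mathfrak{ab}\in\QQ$. Then $\#\QQ\le Y^\eta\,\#\QQ'$, and any ideal $\mathfrak e$ divides at most $(\Nm\mathfrak e)^{-\eta}\#\QQ'$ members of $\QQ'$. By the divisor bound, only a proportion $o(1)$ of the pairs from $\QQ'$ have a greatest common divisor of norm above $N^\eta$. So at least half of the tuples $(\mathfrak b_1,\dots,\mathfrak b_l)\in(\QQ')^l$ satisfy
\[
\Nm\gcd(\mathfrak b_i,\mathfrak b_j)\le N^\eta\qquad(i\ne j).
\]

Take such a tuple, with the corresponding vectors $\bm_i$ and denominator $\mathfrak s$. Since $\boldsymbol\gamma(\bm_i)$ is the whole sum minus the other terms, $\mathfrak{ab}_i$ divides $\mathfrak{sa}\prod_{j\ne i}\mathfrak b_j$. Hence
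\[
\mathfrak b_i\ \Big|\ \mathfrak s\prod_{j\ne i}\gcd(\mathfrak b_i,\mathfrak b_j).
\]
The product has norm at most $N^{l\eta}$. By the divisor bound again, $\mathfrak s$ leaves $O(N^{2l\eta})$ possibilities for each $\mathfrak b_i$. It follows that $(\#\QQ')^l\ll H^{rx}N^{2l^2\eta}$, and so
\[
\#\QQ\ll H^{5r/7}N^{C\e^2}.
\]
Some denominator therefore occurs $\gg H^{2r/7}N^{-C\e^2}$ times. This exceeds $H^{r/4}$, as $H>N^{\e/(2k)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We construct a strictly increasing chain of subspaces $W$, each controlled by a pair $(q,P)$ with
\begin{equation}\label{invariant}
P\ge D(W)^JN^{(2h-\dim W)\e}.
\end{equation}
Begin with $W=0$ and $(q,P)=(1,N)$. Here \eqref{invariant} holds because $D(0)\ll M^h$ and $N=M^{hJ}N^{hJ\e}$.

Given $W$ and $(q,P)$, divide $P$ by a large constant so that Lemma \ref{large} applies, and take $\RR_1,u,L$ from Lemma \ref{common}. Let $W'$ be the span of $W$ and $\RR_1$, and put $G=D(W)/D(W')\ge1$. Then $W'\ne W$, and $\#\RR_1\ll G^r$ by \eqref{classes}. Hence
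\[
L\ll G^{4k}N^{\e/2+\eta}.
\]

Pass to the pair $(qu,P/L)$. By \eqref{scale}, every vector of $\RR_1$ now satisfies the bound required of $\bm_1$ in Lemma \ref{extend}, and further rescaling preserves this bound. Apply that lemma successively to vectors of $\RR_1$ forming a basis of $W'/W$. The losses telescope, and we obtain a pair $(q',P')$ controlling $W'$ with
\[
P'\gg\frac P{LG}\gg PG^{-4k-1}N^{-\e/2-\eta}.
\]
Since $4k+1\le J$, this gives \eqref{invariant} for $W'$ and $P'$.

After $h+1$ steps we have a subspace of $K^h$ of dimension greater than $h$. This contradiction shows that \eqref{none} is false.
\end{proof}

For quadratic polynomials we need one more lemma. A \emph{box} in $K_\infty^2$ is a set of the form $|\sigma x_i|\le B_{i,\sigma}$, with $B_{i,\sigma}=B_{i,\bar\sigma}>0$.

\begin{lem}\label{line}
Let $\Lambda\subset K_\infty^2$ be a lattice which is an $\OO$-module, and let $B$ be a box containing $R$ points of $\Lambda$. If $R>C\operatorname{vol}(B)/\det\Lambda$ for a sufficiently large $C$, then these points lie on one line $Kv$ with $v\in\Lambda$. Moreover, $\lambda B$ contains $\gg\lambda^rR$ points of $\Lambda\cap Kv$ for $0<\lambda\le1$.
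\end{lem}

\begin{proof}
Suppose that two of the points are independent over $K$. Their multiples by an integral basis are $2r$ independent lattice points in a bounded dilate of $B$. Thus $\Lambda$ has a fundamental domain inside such a dilate, and $R\ll\operatorname{vol}(B)/\det\Lambda$. This proves the first assertion. The second is \eqref{cover} in the real span of $Kv$, which has dimension $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $f=\alpha_kx^k+\dots+\alpha_1x$. Apply Lemma \ref{large} with $W=0$ and $(q,P)=(1,N)$, so that $H\le MN^{C\eta}$. Put $L_0=H^kN^{2\eta}$. By Theorem \ref{t3} and \eqref{element}, for each $m\in\RR$ there is $u_m\in\OO$ with
\begin{equation}\label{um}
0<|u_m|\le L,\qquad\|mu_m\alpha_j\|\le LN^{-j}\quad(1\le j\le k),
\end{equation}
where for the moment $L=L_0$.

If $k\ge3$, then $k+1\le J$ and so $ML_0\le N$. The element $n=mu_m$ satisfies $0<|n|\le N$ and
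\[
\|f(n)\|\le\sum_j|n|^{j-1}\|n\alpha_j\|\le kL_0/N\le k/M,
\]
contrary to \eqref{none}.

Now let $k=2$, so that $M=N^{1/2-\e}$ and $L_0\le N^{1-\e}$. As in the rational case \cite{sch,b86}, we must use all the $m\in\RR$ together. A nonzero $z\in\OO$ with $|z|\le N^2$ has $O(N^\eta)$ divisors $m$ with $|m|\le N$. This follows from the divisor bound for ideals, since by the unit theorem an ideal has $O(\log^rN)$ generators of this size.

The products $z=mu_mv$ with $m\in\RR$, $v\in\OO$ and $0<|v|\le N/L_0$ therefore take at least
\[
(N/H)^rN^{-C\eta}\ge M^rN^\e
\]
values. They satisfy $|z|\le MN$ and $\|z\alpha_2\|\le1/N$. Apply Lemma \ref{line} to the lattice of points $(z,z\alpha_2-a)$ with $z\in\OO$ and $a\in\OO^*$. We obtain $\gamma\in K$ such that
\begin{equation}\label{ratio}
|z|\le MN,\quad|z\alpha_2-a|\le1/N\quad\Longrightarrow\quad a=\gamma z.
\end{equation}
Let $\fq$ be the denominator of $\gamma$, and put $\beta=\alpha_2-\gamma$ and $Z_\sigma=\max(1,MN^2|\sigma\beta|)$. Take $u$ from \eqref{mink}, and write $L_1$ for the number $L$ occurring there. Then $|u|\le L_1$, and $\|mu\alpha_2\|\le L_1N^{-2}$ for all $m\in\RR$. If $L_1\le L_0$, Lemma \ref{poisson} gives $\|mu\alpha_1\|\le L_1N^{\eta-1}$, and we replace every $u_m$ by $u$. In either case \eqref{um} now holds with
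\[
L=\min(L_0,L_1)N^\eta.
\]

Let $\Lambda$ be the lattice of points $(z,z\alpha_1-a)$ with $z\in\fq$ and $a\in\OO^*$, and let $B$ be the box
\[
|\sigma x_1|\le ML/Z_\sigma,\qquad|x_2|\le L/N.
\]
By \eqref{um} and \eqref{ratio}, the products $z=mu_m$ give at least $H^rN^{-C\eta}$ points of $\Lambda\cap B$ with $z\ne0$. On the other hand,
\[
\frac{\operatorname{vol}(B)}{\det\Lambda}\ll\Big(\frac{ML^2}{L_1N}\Big)^r\le\Big(\frac{MH^2}N\Big)^rN^{C\eta}\le H^rN^{-\e}.
\]
So Lemma \ref{line} applies. Put $\lambda=N/(ML)$. If $\lambda\le1$, then $\lambda B$ contains at least $(N/(MH))^rN^{-C\eta}\ge N^\e$ points of the line. If $\lambda>1$, it contains $B$. In both cases there is a nonzero $z\in\fq$ with
\[
|\sigma z|\le N/Z_\sigma\quad\text{for all }\sigma,\qquad\|z\alpha_1\|\le1/M.
\]
Then $|z|\le N$ and $\|z^2\alpha_2\|\le|z^2\beta|\le1/M$. Hence $\|f(z)\|\le2/M$, which contradicts \eqref{none}.
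\end{proof}

\begin{thebibliography}{99}

\bibitem{b82} R. C. Baker, \emph{Weyl sums and Diophantine approximation}, J. London Math. Soc. (2) \textbf{25} (1982), 25--34.

\bibitem{b86} R. C. Baker, \emph{Diophantine Inequalities}, Oxford University Press, 1986.

\bibitem{b16} R. C. Baker, \emph{Small fractional parts of polynomials}, Funct. Approx. Comment. Math. \textbf{55} (2016), 131--137.

\bibitem{bdg} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{hei} H. Heilbronn, \emph{On the distribution of the sequence $n^2\theta$ (mod $1$)}, Quart. J. Math. Oxford \textbf{19} (1948), 249--256.

\bibitem{hua} L.-K. Hua, \emph{On exponential sums over an algebraic number field}, Canad. J. Math. \textbf{3} (1951), 44--51.

\bibitem{lau} C. F. Lau, \emph{Simultaneously small fractional parts of polynomials}, arXiv preprint, 2024.

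\bibitem{may} J. Maynard, \emph{Simultaneous small fractional parts of polynomials}, Geom. Funct. Anal. \textbf{31} (2021), 150--179.

\bibitem{sch} W. M. Schmidt, \emph{Small Fractional Parts of Polynomials}, CBMS Regional Conference Series in Mathematics 32, American Mathematical Society, 1977.

\bibitem{vau} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{woo} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}
\end{document}
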